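\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[lem]{Example}
\newtheorem{quest}{Open Question}
\newcommand{\cc}{\mathbb C}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}

\title[Value distribution of $J$-complex curves]
{Value Distribution of $J$-complex Curves\\ in the Projective Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Cartan's Second Main Theorem for every smooth tame almost complex
structure on $\cp^2$: an entire curve which is not contained in a line satisfies
$(q-3)T(r)\le\sum N^{[2]}(r,L_i)+O(\sqrt{T\log T})$, off a small set of radii, for
any $q$ lines in general position. The constant $3$ and the truncation level $2$
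are optimal for each such structure. We deduce the defect and ramification
relations and an $abc$-inequality for closed curves. These results follow from two
comparison estimates, in which a curve is compared with a fixed curve and with
its own moving tangent line.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\omega$ be the Fubini--Study form on $X=\cp^2$, normalized to have area $1$ on a
projective line. Let $J$ be a smooth almost complex structure tamed by $\omega$, that is,
$|v|^2:=\omega(v,Jv)>0$ for $v\ne0$. The $J$-holomorphic spheres of degree one are
called \emph{lines}. Gromov showed that they satisfy the incidence axioms of a
projective plane. An \emph{entire curve} is a non-constant solution $f:\cc\to X$ of
\[
\frac{\partial f}{\partial y}=J(f)\frac{\partial f}{\partial x},\qquad z=x+iy .
\]
We call $f$ \emph{non-degenerate} if its image is not contained in a line, and we write
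$f'=\partial f/\partial x$.

For the standard structure, Cartan's theorem tells how often $f$ must meet a given
collection of lines. Its proofs work with linear forms in the homogeneous coordinates
of $f$. A generic $J$ has no non-constant holomorphic functions, even locally, and the
results known for general $J$ concern curves that omit lines altogether. The purpose of
this paper is to show that Cartan's theorem holds for every $J$, with the same constants.

\subsection{The Second Main Theorem}
Let $\Delta_t$ be the disc of radius $t$. For a line $L$ let $\nu_L(z)$ be the
intersection index of $f$ and $L$ at $z$. Put
\[
T(r)=\int_1^r\frac{dt}t\int_{\Delta_t}f^*\omega,\qquad
N^{[k]}(r,L)=\int_1^r\frac{dt}t\sum_{|z|<t}\min\{\nu_L(z),k\},
\]
and $N=N^{[\infty]}$. Note that $T(r)\to\infty$. The symbol $S(r)$ denotes any quantity which
is $O(\sqrt{T(r)\log T(r)})$ as $r\to\infty$ outside a set of finite logarithmic measure.
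Distinct lines are \emph{in general position} if no three of them have a common point.

\medskip\noindent{\bf Theorem A.} {\it
Let $J$ be any smooth tame almost complex structure on $\cp^2$, let $L_1,\dots,L_q$ be lines
in general position, and let $f$ be a non-degenerate entire curve. Then}
\begin{equation}\label{smt}
(q-3)\,T(r)\le\sum_{i=1}^qN^{[2]}(r,L_i)+S(r).
\end{equation}

For no $J$ can the constant $3$ or the level $2$ be lowered. See Examples \ref{ex1} and \ref{ex2}.

\subsection{Defects and ramification}
Set $\delta^{[2]}(L)=1-\limsup_{r\to\infty}N^{[2]}(r,L)/T(r)$.

\medskip\noindent{\bf Theorem B.} {\it Under the hypotheses of Theorem A:

\smallskip
{\rm(i)} $\sum_i\delta^{[2]}(L_i)\le3$.

\smallskip
{\rm(ii)} If every intersection of $f$ with $L_i$ has index at least $m_i$, where
$2\le m_i\le\infty$, then $\sum_i(1-2/m_i)\le3$.}

\medskip
In particular, an entire curve omitting four lines in general position lies in a line.
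By Picard's theorem that line meets the configuration in at most two points, so it is one
of the three diagonals. For the same reason no entire curve omits five lines in general
position. This recovers the almost complex theorems of Borel and Green type, due to Saleur
and Duval.

\subsection{Closed curves}
The proof also gives the following inequality of $abc$ type.

\medskip\noindent{\bf Theorem C.} {\it
Let $f:\Sigma\to X$ be a $J$-holomorphic map of degree $d$ from a closed connected Riemann
surface of genus $g$, with image not contained in a line. For lines $L_1,\dots,L_q$ in
general position,}
\[
(q-3)\,d\le\sum_{i=1}^q\sum_{z\in\Sigma}\min\{\nu_{L_i}(z),2\}+6(g-1).
\]

\subsection{Comparison estimates}
All three theorems are derived from the statement below. For a function $G$ on a disc write
\[
M_r[G]=\frac1{2\pi}\int_0^{2\pi}G(re^{i\vartheta})\,d\vartheta,\qquad
I_r[G]=\int_1^r\frac{dt}t\int_{\Delta_t}G\,dx\,dy .
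\]
Thus $T(r)=I_r[|f'|^2]$. Put $\lambda(s)=\log(e+1/s)$. We regard $TX$ as a complex vector
bundle by means of $J$.

\medskip\noindent{\bf Comparison Estimates.} {\it

\smallskip\noindent{\bf(a)}
Let $Y$ be a closed almost Hermitian manifold, let $D\subset Y$ be a closed embedded
pseudoholomorphic curve, and let $\Pi$ be a smooth field of endomorphisms of $TY$ which
annihilates $TD$. Let $g:\Delta_R\to Y$, $1<R\le\infty$, be a pseudoholomorphic map with
image not contained in $D$. Then $\delta=\dist(g,D)$ has isolated zeros, and
\begin{equation}\label{compa}
I_r\left[\frac{|\Pi g'|^2}{\delta^2\,\lambda(\delta)^3}\right]
\le C\big(1+I_r[|g'|^2]\big),\qquad 1<r<R,
\end{equation}
where $C$ does not depend on $g$ or $r$.

\smallskip\noindent{\bf(b)}
To each non-constant $J$-holomorphic map $f:\Sigma\to X$ of a connected Riemann surface one can
assign a smooth section $W\,dz^3$ of $K_\Sigma^{3}\otimes f^*\det TX$, the \emph{Wronskian}.
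It vanishes identically if and only if $f(\Sigma)$ lies in a line. For a fixed unitary
connection on $\det TX$ it satisfies
\begin{equation}\label{compb}
|\nabla_{\bar z}W|\le C\,|f'|\,|W| ,
\end{equation}
where $C$ depends only on $J$.}

\subsection{Notes}
{\sl 1.} For the standard structure Theorem A is due to Cartan \cite{Ca}, with the smaller
error term $O(\log rT)$. The general form that we prove in Proposition \ref{general} is,
in the standard case, that of Vojta \cite{Vo} and Ru \cite{Ru1}.

\smallskip\noindent{\sl 2.} The closest results for non-integrable $J$ are Duval's theorem
\cite{Du} that the complement of five lines in general position is hyperbolic, and Saleur's
theorem \cite{Sa} on discs omitting four lines. The Pl\"ucker formulas for closed curves were
obtained by Sikorav \cite{Si}; see also \cite{Mc}. The count of the zeros of $W$ in the proof of
Theorem C is a formula of this kind. To my knowledge no defect relation for lines in general
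position was known for general $J$, even with a constant larger than $3$.

\smallskip\noindent{\sl 3.} The starting point is the idea behind the Comparison Theorem of
Ivashkovich and Shevchishin \cite{IS}. The difference $w$ of two $J$-complex curves, measured
normally to one of them, satisfies $|\bar\partial w|\le h|w|$, and this inequality can
replace holomorphy. They apply it at a point to find the order of contact. We keep track of
the bound $h\le C|f'|$ and integrate over large discs. The failure of holomorphy then costs a
\emph{length}, which is negligible in comparison with the \emph{area}. Estimate (a) is an
integrated comparison with a fixed curve. Estimate (b) is the infinitesimal comparison with
the tangent line, which changes from point to point.

\smallskip\noindent{\sl 4.} Several further ideas are borrowed. The length--area argument and
the combination of singular weights on a curve and its derived curve come from Ahlfors
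\cite{Ah1,Ah2}. Logarithmic weights of this kind appear in \cite{CG}. Wronskians formed with
a connection were used by Siu \cite{Su}. The computation in Section \ref{secA} is akin to
Rosay's construction of plurisubharmonic functions with a $\log\log$ pole along a $J$-complex
curve \cite{Ro}. He also showed that a logarithmic pole is in general impossible, so the usual
Poincar\'e--Lelong formalism is not available here.

\smallskip\noindent{\sl 5.} In contrast to \cite{IS}, we assume that $J$ is smooth.
The Lipschitz case is not treated.

\section{Jensen's Formula for Solutions of $\bar\partial$-Inequalities}

\subsection{Preliminaries}
The letters $C$ and $c$ denote positive constants depending only on the fixed geometric data.
Constants in $O(\cdot)$ may also depend on $f$. We write
$\nabla_z=\frac12(\nabla_x-i\nabla_y)$ and $\nabla_{\bar z}=\frac12(\nabla_x+i\nabla_y)$.
Green's formula reads
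\begin{equation}\label{green}
M_r[u]-M_1[u]=\tfrac2\pi\, I_r[u_{z\bar z}].
\end{equation}

We use the similarity principle in the following form \cite[Lemma 3.1]{IS}.

\begin{lem}\label{simil}
Let $u\not\equiv0$ be a smooth $\cc^n$-valued function on a disc with $|u_{\bar z}|\le h|u|$,
where $h$ is locally bounded. Then near each zero $z_0$ one has $u=(z-z_0)^kv$, with $k\ge1$
and with $v$ continuous and non-zero at $z_0$.
\end{lem}

The lemma applies equally to sections of a bundle satisfying $|\nabla_{\bar z}u|\le h|u|$,
since the connection form can be absorbed in $h$. On a connected surface such a section
either vanishes identically or has isolated zeros. We call $k$ the order of the zero.

\begin{lem}\label{borel}
Let $G\ge0$ be locally integrable on $\cc$. For $r\ge1$ outside a set of finite logarithmic measure,
\[
\int_{\Delta_r}G\le(1+I_r[G])^2,\qquad M_r[G]\le(1+I_r[G])^4 .
\]
\end{lem}

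\begin{proof}
If $\psi\ge0$ is non-decreasing and locally absolutely continuous on $[0,\infty)$, then
$\int\psi'(1+\psi)^{-2}\le1$. Hence $\psi'\le(1+\psi)^2$ off a set of measure at most $1$.
Apply this to $\phi(s)=I_{e^s}[G]$ and to $\phi'$. For $r=e^s$ we have
$\phi'=\int_{\Delta_r}G$ and $\phi''=2\pi r^2M_r[G]$.
\end{proof}

For an entire curve $f$ put
\[
A(t)=\int_{\Delta_t}f^*\omega,\qquad \ell(t)=\int_{|z|=t}|f'|\,|dz|,\qquad
\Lambda(r)=\int_1^r\ell(t)\frac{dt}t .
\]
We have $A(1)>0$ and $\ell(t)^2\le2\pi tA'(t)$. By the Cauchy--Schwarz inequality,
\[
\Lambda(r)^2\le\int_1^r\frac{A\,dt}t\int_1^r\frac{\ell^2\,dt}{tA}
\le2\pi\,T(r)\log\frac{A(r)}{A(1)} .
\]
Lemma \ref{borel} bounds $A(r)$ by $(1+T(r))^2$. Therefore
\begin{equation}\label{length}
\Lambda(r)=S(r).
\end{equation}

\subsection{Jensen's formula}

\begin{lem}\label{jensen}
Let $E$ be a Hermitian line bundle over $X$ with a unitary connection and with
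$c_1(E)=k[\omega]$. Let $f$ be an entire curve, and let $s\not\equiv0$ be a smooth section of
$f^*E$ with $|\nabla_{\bar z}s|\le C|f'||s|$. Let $n_s(t)$ be the sum of the orders of the zeros
of $s$ in $\Delta_t$, and put $N_s(r)=\int_1^rn_s(t)\,dt/t$. Then
\[
M_r[\log|s|]=N_s(r)-kT(r)+S(r).
\]
\end{lem}

\begin{proof}
Off the zeros write $\nabla s=(d\log|s|+i\,a)\,s$, where $a$ is a real $1$-form. The Chern form
of $E$ equals $k\omega+d\beta$ for a smooth $1$-form $\beta$ on $X$, and its pull-back equals
$-da/2\pi$. If the circle $|z|=t$ contains no zero, Stokes' theorem and Lemma \ref{simil} give
\[
\frac1{2\pi}\oint_{|z|=t}a=n_s(t)-kA(t)-\oint_{|z|=t}f^*\beta=n_s(t)-kA(t)+O(\ell(t)).
\]
In polar coordinates $z=te^{i\vartheta}$,
\[
\operatorname{Re}\frac{2e^{-i\vartheta}\nabla_{\bar z}s}{s}
=\partial_t\log|s|-\frac1t\,a(\partial_\vartheta),
\]
and the left side is $O(|f'|)$. Averaging over the circle, we obtain
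\[
t\,\frac d{dt}M_t[\log|s|]=n_s(t)-kA(t)+O(\ell(t)).
\]
This holds for all $t$ outside a discrete set, and $M_t[\log|s|]$ is continuous in $t$ by
Lemma \ref{simil}. Divide by $t$, integrate, and use \eqref{length}.
\end{proof}

\subsection{The First Main Theorem}
We need the following facts about lines. See \cite[2.4.A]{Gr} and, for details, \cite{Si} or \cite{Mc}.
Let $\pi:Z\to X$ be the bundle of complex lines in $TX$.

\begin{itemize}
\item[(L1)] Lines are smoothly embedded spheres. Two distinct lines meet in exactly one point,
and they meet transversally.
\item[(L2)] Each element of $Z$ is tangent to exactly one line. The lifts
$\tilde L=\{T_pL:p\in L\}$ are the leaves of a smooth foliation $\mathcal F$ of $Z$.
\end{itemize}

Put $d_L(z)=\dist(f(z),L)$ and $m(r,L)=M_r[\log(1/d_L)]$.

\begin{lem}\label{fmt}
If an entire curve $f$ is not contained in the line $L$, then
\[
m(r,L)+N(r,L)=T(r)+S(r).
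\]
Moreover, for any $J$-holomorphic disc not contained in $L$, the function $d_L$ is comparable to
$|z-z_0|^{\nu_L(z_0)}$ near each point $z_0$.
\end{lem}

\begin{proof}
Identify a neighborhood of $L$ with a neighborhood of the zero section of the complex line
bundle $TL^\perp$ by the exponential map. The pull-back of $TL^\perp$ to this neighborhood has a
tautological section, which trivializes it off $L$. Gluing with the trivial bundle, we obtain a
line bundle $E$ on $X$ with $c_1(E)=[\omega]$ and a section $s$ vanishing exactly on $L$.

Choose a metric and a unitary connection on $E$. At points of $L$ the derivative $\nabla s$ is
the projection $TX\to TL^\perp$, which is surjective and complex linear. So $|s|$ is comparable
to $\dist(\cdot,L)$, and the antilinear part of $\nabla s$ vanishes on $L$. Hence
\[
|\nabla_{\bar z}(s\circ f)|\le C|f'|\,|s\circ f| .
\]
The order of a zero of $s\circ f$ is its winding number, which is the intersection index.
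Both claims now follow from Lemmas \ref{simil} and \ref{jensen}.
\end{proof}

\section{Comparison with a Fixed Curve}\label{secA}

In this section we prove part (a) of the Comparison Estimates.

\subsection{The normal component}
Near a point of $D$ choose a holomorphic coordinate $\xi$ on $D$ and a complex frame of
$TD^\perp$. The exponential map gives coordinates $(\xi,w)\in\cc\times\cc^{n-1}$ on $Y$ in which
$D=\{w=0\}$ and the almost complex structure is standard at all points of $D$. In a
small chart the Cauchy--Riemann equation takes the form
\begin{equation}\label{cr}
g_{\bar z}=Q(g)\,\overline{g_z}.
\end{equation}
Here $Q$ is a smooth matrix function with $Q(\xi,0)=0$. We shrink the chart so that the derivatives
of $Q$ are bounded, $\|Q\|\le\frac12$ and $|w|^2<e^{-3}$. From now on $w$ also denotes the
corresponding component of $g$.

Since $Q=O(|w|)$, equation \eqref{cr} gives the comparison inequality
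\begin{equation}\label{dbar}
|w_{\bar z}|\le C|g'||w| .
\end{equation}
By Lemma \ref{simil} and the connectedness of the disc, the zeros of $\delta$ are isolated.

Differentiating \eqref{cr}, we find
$g_{z\bar z}=(Q\circ g)_z\,\overline{g_z}+Q(g)\,\overline{g_{z\bar z}}$. The derivatives of $Q$
in the $\xi$-directions are $O(|w|)$. Using \eqref{dbar} and $\|Q\|\le\frac12$ we get
\begin{equation}\label{second}
|g_{z\bar z}|\le C\big(|w_z|+|w||g'|\big)|g'|\le C|g'|^2 .
\end{equation}
Similarly, since $\Pi$ annihilates $TD$,
\begin{equation}\label{pi}
|\Pi g'|\le C\big(|w_z|+|w||g'|\big).
\end{equation}

\subsection{Proof of part (a)}
Fix $0<\kappa<e^{-3}$ and put
\[
\rho=|w|^2+\kappa,\qquad h=\frac1{\log(1/\rho)}\in(0,\tfrac12).
\]
The constants below do not depend on $\kappa$.

\smallskip\noindent{\sl Step 1. The Laplacian of $h$.}
By \eqref{dbar} and \eqref{second},
\begin{gather*}
|\rho_z|\le\rho^{1/2}\big(|w_z|+C\rho^{1/2}|g'|\big),\\
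\rho_{z\bar z}=|w_z|^2+|w_{\bar z}|^2+2\operatorname{Re}\langle w_{z\bar z},w\rangle
\ge|w_z|^2-C\rho^{1/2}|w_z||g'|-C\rho|g'|^2 .
\end{gather*}
Since $dh/d\rho=h^2/\rho$, we have $h_z=h^2\rho_z/\rho$ and
\begin{align*}
h_{z\bar z}&=\frac{h^2}\rho\Big(\rho_{z\bar z}-(1-2h)\frac{|\rho_z|^2}\rho\Big)\\
&\ge\frac{2h^3|w_z|^2}\rho-C\,\frac{h^2|w_z||g'|}{\rho^{1/2}}-C|g'|^2 .
\end{align*}

\smallskip\noindent{\sl Step 2. Localization in the target.}
Let $0\le\chi\le1$ be a smooth function with compact support in the chart. Put
\[
\varphi=\chi(g)^2h,\qquad b=\chi(g)\,h^{3/2}\rho^{-1/2}|w_z| ,
\]
both extended by zero to $\Delta_R$. Then $\varphi$ is smooth and $0\le\varphi\le1$. We have
$|(\chi(g)^2)_z|\le C\chi(g)|g'|$. By \eqref{second} we also have
$|(\chi(g)^2)_{z\bar z}|\le C|g'|^2$. Together with Step 1 this gives
\[
\varphi_{z\bar z}\ge2b^2-Cb|g'|-C|g'|^2\ge b^2-C|g'|^2 .
\]
By \eqref{green}, $I_r[b^2]\le C(1+I_r[|g'|^2])$. Letting $\kappa\to0$ and using Fatou's lemma,
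we obtain
\begin{equation}\label{chart}
I_r\left[\frac{\chi(g)^2|w_z|^2}{|w|^2\log^3(1/|w|^2)}\right]\le C\big(1+I_r[|g'|^2]\big).
\end{equation}

\smallskip\noindent{\sl Step 3. Summation.}
Choose finitely many charts and cut-off functions so that the sets $\{\chi=1\}$ cover a
neighborhood $U$ of $D$. On each of these sets $\delta$ is comparable to $|w|$, and
$\lambda(\delta)$ is comparable to $\log(1/|w|^2)$. So where $g\in U$, the integrand of
\eqref{compa} is controlled by \eqref{pi} and \eqref{chart}. Where $g\notin U$ it is at most
$C|g'|^2$. This proves \eqref{compa}. \qed

\section{Comparison with the Tangent Line}

\subsection{The Gauss lift}
Let $\nabla$ be the canonical connection of the almost Hermitian manifold $X$; see \cite{Ga}.
It preserves $J$ and the metric, and its torsion vanishes on all pairs $(v,Jv)$. For a
$J$-holomorphic map $f$ it follows that
$\nabla_yf'=\nabla_x(Jf')=i\nabla_xf'$, that is,
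\begin{equation}\label{hol}
\nabla_{\bar z}f'=0 .
\end{equation}
Write $f''=\nabla_zf'=\nabla_xf'$. If $R$ denotes the curvature of $\nabla$, then
\begin{equation}\label{curv}
\nabla_{\bar z}f''=-\tfrac i2R(f',Jf')f' .
\end{equation}

On a Riemann surface the operator $\nabla_{\bar z}$ defines a holomorphic structure on $f^*TX$.
So for non-constant $f$ we can write locally $f'=(z-z_0)^ke$, where $e$ is smooth and nowhere
zero and $\nabla_{\bar z}e=0$. The \emph{Gauss lift} $\tilde f=[e]$ is therefore a smooth map
into $Z$, also at the critical points of $f$.

Let $\tau\subset\pi^*TX$ be the tautological line bundle. The connection splits $TZ$ into a
horizontal part $\pi^*TX$ and a vertical part $V=\Hom(\tau,\pi^*TX/\tau)$. Both are Hermitian
bundles, and their orthogonal sum makes $Z$ an almost Hermitian manifold, with structure
$\tilde J$. The vertical part of $d\tilde f$ is $e\mapsto\nabla e \bmod e$. Since
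$\nabla_ye=i\nabla_xe$, the map $\tilde f$ is $\tilde J$-holomorphic. In particular, the leaves
$\tilde L$ of $\mathcal F$ are closed embedded $\tilde J$-holomorphic curves. Where $f'\ne0$,
\begin{equation}\label{normlift}
|\tilde f'|^2=|f'|^2+\frac{|f'\wedge f''|^2}{|f'|^4}.
\end{equation}

\begin{lem}\label{growth}
For an entire curve, $I_r[|\tilde f'|^2]=O(T(r))$ as $r\to\infty$ outside a set of finite
logarithmic measure.
\end{lem}

\begin{proof}
Where $f'\ne0$, formulas \eqref{hol}--\eqref{normlift} give
\[
(\log|f'|^2)_{z\bar z}=\frac{|f'\wedge f''|^2}{|f'|^4}
+\frac{\langle\nabla_{\bar z}f'',f'\rangle}{|f'|^2}\ge|\tilde f'|^2-C|f'|^2 .
\]
The zeros of $f'$ contribute positive point masses, so the inequality holds on $\cc$ in the sense
of distributions. By \eqref{green} and the concavity of the logarithm,
\[
\tfrac2\pi I_r[|\tilde f'|^2]\le CT(r)+\log M_r[|f'|^2]+O(1).
\]
Now apply Lemma \ref{borel}.
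\end{proof}

\subsection{The Wronskian}
Let $l\in Z$ and $v\in l$. By (L2) there is a unique vector $\zeta(v)\in T_l\mathcal F$ projecting
to $v$. It depends smoothly on $(l,v)$ and is complex linear in $v$. Denote its vertical part by
$\zeta^V(v)\in\Hom(l,T_{\pi(l)}X/l)$, and put
\[
\Gamma(v)=v\wedge\big(\zeta^V(v)\,v\big).
\]
This expression is cubic in $v$. So $\Gamma$ is a smooth section of
$\Hom(\tau^{3},\pi^*\det TX)$ over the compact manifold $Z$. Regarding $f'$ as a section of
$\tilde f^*\tau$, define
\begin{equation}\label{wronsk}
W=f'\wedge f''-\Gamma(f').
\end{equation}
This is a smooth section of $f^*\det TX$. Under a holomorphic change of parameter $z=\psi(\hat z)$
both terms are multiplied by $(\psi')^3$. Hence $W\,dz^3$ is globally defined.

The vector $\tilde f'$ projects to $f'$. Therefore
\[
\tilde f'=\zeta(f')+\eta ,\qquad \eta\in V .
\]
The vertical vector $\eta$ measures the deviation of $f$ from its tangent line. From the
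definitions, $W=f'\wedge\eta(f')$, and so
\begin{equation}\label{Weta}
|W|=|f'|^2\,|\eta| .
\end{equation}

\subsection{Proof of part (b)}
The zeros of $f'$ are isolated. By \eqref{Weta}, $W\equiv0$ if and only if $\eta\equiv0$.
This means that $\tilde f$ is tangent to $\mathcal F$, that is, that $f$ lies in a line.

To prove \eqref{compb}, give $\tau$ the connection obtained from $\nabla$ by orthogonal
projection. Then \eqref{hol} also holds in $\tilde f^*\tau$. For $u\in TZ$ put
$\nabla''_u=\frac12(\nabla_u+i\nabla_{\tilde Ju})$. This is real linear in $u$.
Differentiating \eqref{wronsk} and using \eqref{hol} and \eqref{curv}, we find
\begin{equation}\label{dW}
\nabla_{\bar z}W=B(f')-(\nabla''_\eta\Gamma)(f'),
\end{equation}
where, for a non-zero vector $v\in TX$,
\[
B(v)=-\tfrac i2\,v\wedge R(v,Jv)v-(\nabla''_{\zeta(v)}\Gamma)(v).
\]

The quantity $B(v)$ depends on the vector $v$ alone. Apply \eqref{dW} to a local holomorphic
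parametrization of the line tangent to $v$, chosen to have derivative $v$ at the origin. For this
map $W\equiv0$ and $\eta\equiv0$. Hence $B(v)=0$.

Returning to $f$, we conclude from \eqref{dW} and \eqref{Weta} that
\[
|\nabla_{\bar z}W|\le C|\eta||f'|^3=C|f'||W|
\]
wherever $f'\ne0$. By continuity this holds everywhere. \qed

\section{Proof of Theorems A, B and C}

\subsection{A pointwise inequality}
In this subsection $f:\Delta_R\to X$, $1<R\le\infty$, is a $J$-holomorphic map with image not
contained in a line. For a line $L$ put $\tilde d_L=\dist(\tilde f,\tilde L)$. Since $\pi$ does not
increase distances, $d_L\le\tilde d_L$. Off a discrete set define
\[
G_L=\frac{\tilde d_L^{\,2}\,|f'|^2}{d_L^2\,\lambda(d_L)^3},\qquad
H_L=\frac{|\eta|^2}{\tilde d_L^{\,2}\,\lambda(\tilde d_L)^3}.
\]

\begin{lem}\label{GH}
$I_r[G_L+H_L]\le C\big(1+I_r[|\tilde f'|^2]\big)$. In particular, $G_L$ and $H_L$ are locally integrable.
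\end{lem}

\begin{proof}
{\sl Step 1. Estimate of $G_L$.} Let $\Pi$ be a smooth field of endomorphisms of $TX$ which along $L$
is the orthogonal projection onto $TL^\perp$. We claim that for a unit vector $v\in T_pX$,
\begin{equation}\label{angle}
\dist([v],\tilde L)\le C\big(\dist(p,L)+|\Pi v|\big).
\end{equation}
Transport $v$ by $\nabla$ along a shortest path from $p$ to $L$. We obtain a unit vector $v_0$ at a
point $p_0\in L$ with
\[
\dist([v],[v_0])\le\dist(p,L),\qquad |\Pi v_0|\le|\Pi v|+C\dist(p,L).
\]
In the fibre over $p_0$ the distance from $[v_0]$ to $T_{p_0}L$ is at most $C|\Pi v_0|$.
This proves \eqref{angle}. It follows that
\[
G_L\le C\,\frac{|\Pi f'|^2}{d_L^2\,\lambda(d_L)^3}+C|f'|^2 .
\]
Apply \eqref{compa} with $Y=X$ and $D=L$, and use $|f'|\le|\tilde f'|$.

\smallskip\noindent{\sl Step 2. Estimate of $H_L$.} Now let $\Pi$ be the orthogonal projection of $TZ$
onto $T\mathcal F^\perp$. Since $V\cap T\mathcal F=0$ and $Z$ is compact,
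$|\eta|\le C|\Pi\eta|=C|\Pi\tilde f'|$. Apply \eqref{compa} with $Y=Z$, $D=\tilde L$ and $g=\tilde f$.
\end{proof}

\begin{lem}\label{point}
Let $L_1,\dots,L_q$ be distinct lines, $q\ge2$. Put $d_i=d_{L_i}$,
$F=\sum_i(G_{L_i}+H_{L_i})$ and $\lambda_*=\sum_i\lambda(d_i)$. Then off a discrete set
\begin{equation}\label{main}
\frac{|W|^2}{(d_i\,d_j)^2}\le C\,\lambda_*^9\,F^3\qquad\text{for all }i\ne j .
\end{equation}
\end{lem}

\begin{proof}
The leaves $\tilde L_i$ and $\tilde L_j$ are compact and disjoint. So at a given point we may
assume, after exchanging $i$ and $j$, that $\tilde d_{L_j}\ge c$. By \eqref{Weta},
\[
G_{L_i}\,G_{L_j}\,H_{L_i}
=\frac{|W|^2\;\tilde d_{L_j}^{\,2}}
{(d_id_j)^2\,\lambda(d_i)^3\,\lambda(d_j)^3\,\lambda(\tilde d_{L_i})^3}.
\]
The left side is at most $F^3$. Since $\lambda$ is decreasing,
$\lambda(\tilde d_{L_i})\le\lambda(d_i)$, and \eqref{main} follows.
\end{proof}

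\subsection{Zeros of the Wronskian}
By \eqref{compb} and Lemma \ref{simil}, the zeros of $W$ are isolated and have positive orders.

\begin{lem}\label{trunc}
Let $f$ be a $J$-holomorphic map of a connected Riemann surface with image not contained in a line.
If $L_1,\dots,L_q$ are in general position, then at every point $z_0$
\[
\sum_i\big(\nu_{L_i}(z_0)-\min\{\nu_{L_i}(z_0),2\}\big)\le\ord_{z_0}W .
\]
\end{lem}

\begin{proof}
Choose a coordinate disc $\Delta_2$ centered at $z_0$. Since $W$ has isolated zeros, the image of this
disc is not contained in a line. At most two of the $L_i$ pass through $f(z_0)$. Choose two distinct
lines $L,L'$ through $f(z_0)$ that include these. Let $\nu,\nu'\ge1$ be their intersection indices with
$f$ at $z_0$, and let $k=\ord_{z_0}W$.

Apply Lemma \ref{point} to the pair $L,L'$, and take cube roots. By Lemmas \ref{simil},
\ref{fmt} and \ref{GH}, the function
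\[
|z|^{2(k-\nu-\nu')/3}\,\log^{-3}(1/|z|)
\]
is integrable near $0$. Hence its exponent is at least $-2$, which means that $k\ge\nu+\nu'-3$.

If $\nu=\nu'=1$, the claim is trivial. Otherwise $\min\{\nu,2\}+\min\{\nu',2\}\ge3$, so the left
side of the claimed inequality is at most $\nu+\nu'-3\le k$.
\end{proof}

\subsection{The general form of the Second Main Theorem}
Let $N_W(r)$ be the counting function of the zeros of $W$. The next statement requires no general position.

\begin{prop}\label{general}
For a non-degenerate entire curve and any distinct lines $L_1,\dots,L_q$, $q\ge2$,
\[
M_r\Big[\max_{i\ne j}\log\frac1{d_i\,d_j}\Big]+N_W(r)\le3\,T(r)+S(r).
\]
\end{prop}

\begin{proof}
Take logarithms in \eqref{main} and average over the circle. By concavity,
\begin{equation}\label{avg}
M_r\Big[\max_{i\ne j}\log\frac1{d_id_j}\Big]+M_r[\log|W|]
\le\tfrac92\log M_r[\lambda_*]+\tfrac32\log M_r[F]+C .
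\end{equation}
Outside a set of finite logarithmic measure the following bounds hold. By Lemma \ref{fmt},
$M_r[\lambda_*]=O(T)$. By Lemmas \ref{GH} and \ref{growth}, $I_r[F]=O(T)$, and then
$M_r[F]=O(T^4)$ by Lemma \ref{borel}. So the right side of \eqref{avg} is at most $O(\log T)$.

The space of tame structures is connected, so $c_1(TX,J)=3[\omega]$. By \eqref{compb} we may apply
Lemma \ref{jensen} to $W$. It gives
\[
M_r[\log|W|]=N_W(r)-3T(r)+S(r).
\]
Substituting this in \eqref{avg} completes the proof.
\end{proof}

\subsection{End of the proofs}
{\sl Proof of Theorem A.} We may assume $q\ge4$. By general position and compactness, at each point
at most two of the $d_i$ are smaller than some $c>0$. Hence
\[
\sum_i\log\frac1{d_i}\le\max_{i\ne j}\log\frac1{d_id_j}+C .
\]
Proposition \ref{general} gives $\sum_im(r,L_i)+N_W(r)\le3T(r)+S(r)$. By Lemma \ref{fmt} this becomes
\[
(q-3)\,T(r)\le\sum_iN(r,L_i)-N_W(r)+S(r).
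\]
By Lemma \ref{trunc}, $\sum_iN(r,L_i)-N_W(r)\le\sum_iN^{[2]}(r,L_i)$. This proves \eqref{smt}. \qed

\medskip\noindent{\sl Proof of Theorem B.} For (i), divide \eqref{smt} by $T(r)$ and let $r\to\infty$
outside the exceptional set. For (ii), note that $m(r,L_i)$ is bounded below. So Lemma \ref{fmt} gives
\[
N^{[2]}(r,L_i)\le\frac2{m_i}N(r,L_i)\le\frac2{m_i}T(r)+S(r),
\]
and we conclude in the same way. \qed

\medskip\noindent{\sl Proof of Theorem C.} The bundle $K_\Sigma^3\otimes f^*\det TX$ has degree
$6g-6+3d$, so this is the sum of the orders of the zeros of $W$. For each $i$ we have
$\sum_z\nu_{L_i}(z)=d$. Summing Lemma \ref{trunc} over $\Sigma$, we get
\[
qd-\sum_i\sum_z\min\{\nu_{L_i}(z),2\}\le6g-6+3d . \qed
\]

\section{Examples and Open Questions}

Every tame $J$ admits an embedded $J$-holomorphic sphere of degree two \cite[2.4]{Gr}. Let
$\gamma:\cp^1\to X$ parametrize such a conic. Its intersection number with a line is $2$.
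By positivity of intersections, a tangent line meets it only at the point of tangency, with
index $2$, and a chord meets it in exactly two points. The entire curve $f(z)=\gamma(e^z)$ is
non-degenerate.

\begin{exmp}\label{ex1}
Take the tangent lines at $\gamma(0)$ and $\gamma(\infty)$ and the line joining these two points.
These three lines are in general position, and $f$ omits all of them. So for every $J$ the bound $3$ in
Theorem B is attained, and the constant $3$ in \eqref{smt} cannot be lowered.
\end{exmp}

\begin{exmp}\label{ex2}
The lines through a point $o$ foliate $X\setminus\{o\}$, and no open piece of the conic lies in a line.
So the points of the conic whose tangent passes through $o$ form a closed nowhere dense set.
We can therefore choose, one after another, any number $q$ of tangent lines in general position.
For each of them
\[
N^{[1]}(r,L_i)=\tfrac12N(r,L_i)\le\tfrac12T(r)+S(r).
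\]
For $q\ge7$ we have $q-3>q/2$. Hence, for every $J$, inequality \eqref{smt} becomes false if
$N^{[2]}$ is replaced by $N^{[1]}$.
\end{exmp}

\medskip
The methods above leave three questions open.

\begin{quest}
Does Theorem A hold for Lipschitz-continuous $J$? The local theory of \cite{IS} is available in that
case, but our construction of $W$ uses the smoothness of $\mathcal F$.
\end{quest}

\begin{quest}
The square root in the error term comes only from \eqref{length}. Can it be replaced by
$O(\log rT)$, as in the integrable case?
\end{quest}

\begin{quest}
For the standard structure, Ru \cite{Ru2} extended the bound $3$ on the sum of the untruncated defects
to algebraic curves of any degree in general position, when $f$ is algebraically non-degenerate.
Is the same true for every tame $J$?
\end{quest}

\begin{thebibliography}{Ah2}

\bibitem[Ah1]{Ah1} L. Ahlfors, {\sl Zur Theorie der \"Uberlagerungsfl\"achen}, Acta Math. {\bf 65} (1935).

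\bibitem[Ah2]{Ah2} L. Ahlfors, {\sl The theory of meromorphic curves}, Acta Soc. Sci. Fennicae,
Nova Ser. A {\bf 3} (1941), no.~4.

\bibitem[Ca]{Ca} H. Cartan, {\sl Sur les z\'eros des combinaisons lin\'eaires de $p$ fonctions holomorphes
donn\'ees}, Mathematica (Cluj) {\bf 7} (1933).

\bibitem[CG]{CG} M. Cowen, P. Griffiths, {\sl Holomorphic curves and metrics of negative curvature},
J. Analyse Math. {\bf 29} (1976).

\bibitem[Du]{Du} J. Duval, {\sl Un th\'eor\`eme de Green presque complexe}, Ann. Inst. Fourier {\bf 54} (2004).

\bibitem[Ga]{Ga} P. Gauduchon, {\sl Hermitian connections and Dirac operators},
Boll. Un. Mat. Ital. B (7) {\bf 11} (1997).

\bibitem[Gr]{Gr} M. Gromov, {\sl Pseudo holomorphic curves in symplectic manifolds},
Invent. Math. {\bf 82} (1985).

\bibitem[IS]{IS} S. Ivashkovich, V. Shevchishin, {\sl Local properties of $J$-complex curves in
Lipschitz-continuous structures}, Math. Z. {\bf 268} (2011).

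\bibitem[Mc]{Mc} B. McKay, {\sl Dual curves and pseudoholomorphic curves}, Selecta Math. {\bf 9} (2003).

\bibitem[Ro]{Ro} J.-P. Rosay, {\sl Pluri-polarity in almost complex structures}, Math. Z. {\bf 265} (2010).

\bibitem[Ru1]{Ru1} M. Ru, {\sl On a general form of the second main theorem},
Trans. Amer. Math. Soc. {\bf 349} (1997).

\bibitem[Ru2]{Ru2} M. Ru, {\sl A defect relation for holomorphic curves intersecting hypersurfaces},
Amer. J. Math. {\bf 126} (2004).

\bibitem[Sa]{Sa} B. Saleur, {\sl Un th\'eor\`eme de Bloch presque complexe}, Ann. Inst. Fourier {\bf 64} (2014).

\bibitem[Si]{Si} J.-C. Sikorav, {\sl Dual elliptic planes}, S\'emin. Congr. {\bf 9}, Soc. Math. France, 2004.

\bibitem[Su]{Su} Y.-T. Siu, {\sl Defect relations for holomorphic maps between spaces of different
dimensions}, Duke Math. J. {\bf 55} (1987).

\bibitem[Vo]{Vo} P. Vojta, {\sl On Cartan's theorem and Cartan's conjecture}, Amer. J. Math. {\bf 119} (1997).

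\end{thebibliography}

\end{document}
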